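\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Kos}{\mathsf{K}}
\DeclareMathOperator{\Kh}{Kh}
\newcommand{\rKh}{\widetilde{\Kh}}
\DeclareMathOperator{\Mor}{Mor}
\def\co{\colon\thinspace}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{Conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}
\title[Watson's conjecture and torsion]{Watson's structure conjecture and 2-torsion in Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Watson conjectured that his Khovanov-theoretic invariant of a strongly invertible knot is a sum of copies of one four-dimensional graded vector space. We prove this, together with a refinement proposed by Kotelskiy, Watson, and Zibrowius: over $\bz/2\bz$, every special component of the Khovanov multicurve of a Conway tangle has length divisible by four. As an application we prove Shumakovitch's 2-torsion conjecture for all knots with an essential Conway sphere and all prime arborescent knots.
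\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A \emph{strong inversion} on a knot $J \subset S^3$ is an orientation-preserving involution $\rho$ of $S^3$ which maps $J$ to itself and reverses its direction. The quotient of the exterior of $J$ by $\rho$ is a ball, and the image of the axis is a \emph{Conway tangle} $T$, that is, a tangle with four ends. Closing $T$ with $n$ half-twists gives a link $T(n)$, and resolving one of the twists gives a map $\rKh(T(n+1)) \to \rKh(T(n))$ of reduced Khovanov homology groups. From this system Watson extracted a finite-dimensional graded vector space $\varkappa(J,\rho)$ \cite{Watson}. Coefficients are in $\bF = \bz/2\bz$ unless we say otherwise.

\begin{Conj}[Watson, {\cite[Conjecture 28]{Watson}}]
Let $\mathbb{V}$ be the graded vector space with one generator in each of the homological degrees $0,2,3,5$. Then $\varkappa(J,\rho)$ is a direct sum of shifted copies of $\mathbb{V}$. In particular, its dimension is divisible by four.
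\end{Conj}

Kotelskiy, Watson, and Zibrowius assign to any Conway tangle a collection $\rKh(T)$ of immersed curves in the four-punctured sphere \cite{KWZ}. Each curve is either \emph{rational} or \emph{special}, and has a slope and a length \cite{KWZlinear,KWZmutation}. The invariant $\varkappa$ is the contribution of the special curves, a curve of length $m$ supplying $m$ generators. The same authors conjectured that $m$ is a multiple of four for the quotient tangle of every strong inversion, and they showed that this implies Watson's conjecture \cite[Section 3]{KWZstrong}.\footnote{We measure length as in \cite{KLMWZ}. Special lengths are halved in \cite{KWZstrong}, where the conjecture is that they are even.} We prove it for all tangles.

\begin{Thm}\label{thm:main}
Let $T$ be a Conway tangle. Over $\bF$, every special component of $\rKh(T)$ has length divisible by four.
\end{Thm}

\begin{Cor}\label{cor:watson}
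Watson's conjecture is true. Moreover, in the Seifert framing, the rational component of $\rKh(T)$ has slope divisible by four for the quotient tangle $T$ of every strong inversion.
\end{Cor}

The second statement answers a question from \cite{KWZstrong}. That paper checks both statements by computer for knots with at most nine crossings. The later classification of the curves shows that $m$ is even, and to our knowledge nothing stronger was known in general.

Our argument has a parallel in Shumakovitch's map $\nu$ \cite{Shu14}, as Saltz used it to split Khovanov-Floer theories \cite{Saltz}. Saltz assembles $\nu$ from local pieces and checks, one saddle at a time, that it is a chain map in characteristic two. Its relation with the basepoint map, $\nu X_p + X_p \nu = 1$, then makes the homology split into two equal halves. For us the analogue of $X_p$ is the periodicity map $u$ of an infinite twist, and we assemble a map $F$ from local pieces so that
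\[
Fu + uF = 1.
\]
This supplies the missing factor of two. The two constructions are close relatives. Checkerboard color a diagram, give each region a variable $r$, and write a dot as the sum of the two neighboring variables. Then $\nu$ is the sum of $\partial/\partial r$ over the black regions, and $F$ comes from the sum of $r^2\,\partial/\partial r$ over the black regions.

We construct $F$ in Ballinger's version \cite{Ballinger} of the Khovanov-Rozansky matrix factorization complex \cite{KR}. Vector fields such as $r^2\,\partial/\partial r$ have been used to act on link homology before \cite{KRWitt}. Ours is not a symmetry of the complex by itself and needs a quadratic correction. The correction is patterned on the operators of Gorsky, Hogancamp, and Mellit \cite{GHM} and of Sano \cite{Sano}, as is the proof of Lemma \ref{lem:connectivity}.

\subsection{Torsion in Khovanov homology}\label{subsec:introTorsion}

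Theorem \ref{thm:main} bears on an older problem, which we state for knots.

\begin{Conj}[Shumakovitch, \cite{Shu14}]
If $K$ is a nontrivial knot, then $\Kh(K;\bz)$ has an element of order two.
\end{Conj}

Cheng \cite{Cheng}, completing work of Przytycki and Sazdanovi\'c \cite{PS}, recently proved this for semi-adequate knots. Gujral and Wang \cite{GW} showed that a knot without 2-torsion has minimal reduced Khovanov rank among the knots obtained from it by a \emph{proper} rational tangle replacement, meaning one which does not change how the four ends are connected. This settles the case of unknotting number one.

A Conway tangle is \emph{split} if a properly embedded disk in its complement separates its two strands. A Conway sphere is \emph{essential} if neither of the tangles it bounds is split.

\begin{Thm}\label{thm:sphere}
If a knot $K$ has an essential Conway sphere, then $\bz/2\bz$ is a direct summand of $\Kh(K;\bz)$.
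\end{Thm}

We can also drop properness from the inequality of Gujral and Wang, so that it applies, for example, to band surgeries.

\begin{Thm}\label{thm:replacement}
Let $K$ be a knot such that $\Kh(K;\bz)$ has no $\bz/2\bz$ summand. If a link $L$ is obtained from $K$ by any rational tangle replacement, then $\dim \rKh(K) \le \dim \rKh(L)$.
\end{Thm}

\begin{Cor}\label{cor:torsion}
Shumakovitch's conjecture holds for prime arborescent knots. It also holds for knots which are one rational tangle replacement from the unknot or the two-component unlink, and in particular for all $(2,n)$-cable knots.
\end{Cor}

We do not prove Shumakovitch's conjecture for all knots. That problem remains open.

\section{Complexes for Conway tangles}\label{sec:complexes}

We recall the algebraic form of Bar-Natan's tangle invariant \cite{BN} given in \cite{KWZ}. Overall grading shifts are ignored throughout.

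\begin{Def}
Consider the quiver with vertices $\bullet$ and $\circ$, loops $D_\bullet$ and $D_\circ$, and one arrow $S$ in each direction between the vertices. Put $D = D_\bullet + D_\circ$. Let $\B$ be the path algebra modulo $DS = SD = 0$, with $S$ in quantum degree $-1$ and $D$ in quantum degree $-2$. The elements $D_\bullet$, $D_\circ$, $S^2$ are central, and their sum is called $H$. A bar denotes reduction modulo $H$, and $\epsilon = \bar D = \bar S^2$. For bigraded complexes $C, C'$ over $\B$, write
\[
\hom(C,C') = H_*\big(\Mor(C,C')/H\big).
\]
\end{Def}

The idempotents, the two arrows $S$, and their two products form a basis of $\B$ over $\bF[H]$. Adding the coefficients of the last two basis elements defines a symmetric, nondegenerate trace. So for finite complexes, $\Mor(C,C')$ and $\Mor(C',C)$ are dual complexes of free $\bF[H]$-modules.

A Conway tangle $T$ with a marked end $*$ has a complex $C(T)$ over $\B$. The vertices $\bullet$ and $\circ$ are the crossingless tangles of slopes $0$ and $\infty$, the arrow $S$ is a saddle, and $D$ is a dot on the unmarked arc. Write $Q_s$ for the rational tangle of slope $s$ and also for its complex, and put $\Delta(p/q,p'/q') = |pq'-p'q|$. We use three standard facts.

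\begin{enumerate}
\item \emph{Gluing} \cite[Section 4]{KWZ}. Let $T^*$ be the mirror of $T$. Then $\Mor(C(T_1^*),C(T_2))$ is the reduced Bar-Natan complex of $T_1 \cup T_2$, so $\hom(C(T_1^*),C(T_2)) \cong \rKh(T_1\cup T_2)$. When $T_2$ is crossingless, $S$ and $D$ act by the saddle and dot maps.
\item \emph{Twisting.} Adding a crossing at two adjacent unmarked ends induces an $\bF[H]$-linear autoequivalence of the homotopy category of complexes. We call composites of these \emph{twists}. They act on slopes through $PSL_2(\bz)$, and on curves as the corresponding mapping classes \cite[Theorem 1.13]{KWZ}. Three rational tangles whose slopes are pairwise at distance one form an exact triangle.
\item \emph{Dots.} A dot at $*$ is zero. A dot at the end joined to $*$ in $\bullet$ is $D_\circ$, a dot at the end joined to $*$ in $\circ$ is $D_\bullet$, and a dot at the remaining end is $S^2+H$. We say that $D_\circ$, $D_\bullet$, and $S^2$ \emph{belong} to these ends. If a strand runs from $p$ to $p'$ through one crossing, then the backwards saddle $\xi$ at that crossing satisfies $[d,\xi] = X_p + X_{p'} + H$, where $X_p$ is the dot at $p$. Consequently a twist permutes $D_\circ$, $D_\bullet$, $S^2$, up to homotopy, as it permutes the ends.
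\end{enumerate}

\begin{Def}\label{def:pieces}
For $n \ge 1$, let $N_n$ be a complex $\bullet_1 \to \cdots \to \bullet_n$ whose arrows alternate between $D$ and $S^2$. For $n \geq 2$ there are two versions, and they have the same reduction. For even $m \ge 2$, let
\[
M_m = \Big[\circ \xrightarrow{S} \bullet_1 \xrightarrow{D} \bullet_2 \xrightarrow{S^2} \cdots \xrightarrow{S^2} \bullet_{m-1} \xrightarrow{D} \bullet_m \xrightarrow{S} \circ\Big].
\]
If a twist $\tau$ takes the slope $0$ to $s$, we call $\tau N_n$ a \emph{rational piece} of slope $s$ and length $n$, and $\tau M_m$ a \emph{special piece} of slope $s$ and length $m$.
\end{Def}

\begin{Lem}\label{lem:special}\leavevmode
\begin{enumerate}
\item $D_\bullet$ and $S^2$ are null-homotopic on $M_m$.
\item $\hom(M_m,\bullet) = 0$.
\item $\Mor(M_m,\circ)$ is homotopy equivalent to the sum of two copies of $\bF[H]$ and $(m-2)/2$ copies of $\bF[H] \xrightarrow{H} \bF[H]$. The space $\hom(M_m,\circ)$ has one generator in homological degree $-j$ for each $j \in \{0,m+1\} \cup \{2,3,\dots,m-1\}$.
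\end{enumerate}
\end{Lem}

\begin{proof}
A null-homotopy of $D_\bullet$ has an identity map running backwards along each arrow $D$. A null-homotopy of $S^2$ has an identity map running backwards along each arrow $S^2$, and $S$ running backwards along each arrow $S$.

With $A = \bF[\epsilon]/(\epsilon^2)$, the complex $\Mor(M_m,\bullet)/H$ is the exact sequence
\[
0 \to \bF \to A \xrightarrow{\epsilon} \cdots \xrightarrow{\epsilon} A \to \bF \to 0.
\]

In $\Mor(M_m,\circ)$ each $\bullet_j$ contributes $\bF[H]\cdot S$, on which $D$ acts by $0$ and $S^2$ acts by $H$. Each end contributes a free module of rank two, and one of its generators cancels against the neighboring $\bullet_j$.
\end{proof}

The multicurve $\rKh(T)$ is by definition the cone of $H$ on $C(T)$. The classification theorem of \cite{KWZlinear,KWZmutation}, recalled in \cite[Section 2]{KLMWZ}, says that this cone is a direct sum of twists of complexes $\mathbf{r}_n$ and $\mathbf{s}_m$, with $m$ even. The rational complex $\mathbf{r}_n$ has only generators $\bullet$. The special complex $\mathbf{s}_m$ consists of two copies of $M_m$ joined by an arrow $D$ at each end; see \cite[Section 2]{KWZstrong}. We need the following consequence.

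\begin{Prop}\label{prop:pieces}
The complex $\bar C(T)$ is homotopy equivalent to a direct sum of reductions of pieces. If $\rKh(T)$ has a special component of slope $s$ and length $m$, then one of these pieces is special of slope $s$ and length $m$, and conversely.
\end{Prop}

\begin{proof}
The reduction of the cone of $H$ on any complex $C$ is a sum of two copies of $\bar C$. The complex $\mathbf{s}_m$ is the cone of $D_\circ$ on $M_m$, and $D_\circ \simeq H$ there by Lemma \ref{lem:special}. So $\bar{\mathbf{s}}_m$ is a sum of two copies of $\bar M_m$. The complex $\bar{\mathbf{r}}_n$ is a complex of free $\bF[\epsilon]/(\epsilon^2)$-modules, and hence is a sum of complexes $\bar N_j$. Both $\bar N_j$ and $\bar M_m$ are indecomposable, since their endomorphisms of bidegree zero are scalars. Now apply the Krull-Schmidt theorem.
\end{proof}

We call these summands the \emph{pieces of $T$}, or of $C(T)$.

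\section{The periodicity action and matrix factorizations}\label{sec:periodicity}

The complex of an infinite twist, or the Cooper-Krushkal projector \cite{CK}, is
\[
\bP = \Big[\circ \xrightarrow{S} \bullet_1 \xrightarrow{D} \bullet_2 \xrightarrow{S^2} \bullet_3 \xrightarrow{D} \cdots\Big].
\]
Its \emph{periodicity map} $u \co \bP \to \bP$ is the identity $\bullet_{j+2} \to \bullet_j$ together with $S \co \bullet_2 \to \circ$; compare \cite{Hogancamp}. It acts on $\hom(C,\bP)$ by composition. The goal of this section is the following.

\begin{Prop}\label{prop:F}
For every Conway tangle $T$ there is a linear map $F$ on $\hom(C(T),\bP)$ which raises homological degree by two and satisfies $Fu + uF = 1$.
\end{Prop}

\subsection{Local factorizations}\label{subsec:local}

Give the variables $x,y,z$ degree $-2$. Give them also a \emph{weight} in $\bz/2\bz$, with $x$ and $z$ odd and $y$ even.

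\begin{Def}
A \emph{local factorization} is a free $\bF[x,y,z]$-module with a basis, each of whose elements has a degree, a weight, and an integer \emph{level}, together with a map $d$ such that $d^2 = xyz$. We require that $d$ have degree $-3$, preserve weight, and never lower level.
\end{Def}

Write $\Kos(a,b)$ for the module with basis $1,\theta$ and differential $d\theta = a$, $d1 = b\theta$. Put
\[
\Kos_x = \Kos(x,yz), \qquad \Kos_y = \Kos(y,xz).
\]
The \emph{saddle} from either of these to the other is the chain map $\theta \mapsto 1$, $1 \mapsto z\theta$. The two saddles compose to $z$.

A \emph{crossing factorization} is the cone of one of the two saddles, with its source in level $0$ and its target in level $1$. It has a unique weighting in which both generators of $\Kos_y$ are even, and we use that weighting.

Next we lift $\bP$. Put $w_j = y$ for odd $j$ and $w_j = z$ for even $j$. On the free module with basis $\{p_j,n_j\}_{j \in \bz}$, define
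\begin{align*}
dp_j &= x n_j + w_j p_{j+1} + n_{j+2}, & up_j &= p_{j-2}, & gp_j &= 0,\\
dn_j &= yz\, p_j + w_j n_{j+1}, & un_j &= n_{j-2}, & gn_j &= p_{j-2}.
\end{align*}
Using $w_jw_{j+1} = yz$ and $w_{j+2} = w_j$, one computes
\begin{equation}\label{eq:g}
d^2 = xyz, \qquad [d,u] = 0, \qquad [d,g] = xu + 1.
\end{equation}
All three maps preserve the span of the $p_j$ with $j \le -2$, the $n_j$ with $j \le -1$, and $n_0 + zp_{-1}$. Let $P$ be the quotient by this span. It has basis $p_j$ ($j \ge -1$) and $n_j$ ($j \ge 1$).

Give $p_j$ degree $-j$ and weight $\lceil j/2 \rceil$, and give $n_j$ degree $-j-1$ and the opposite weight. Put $p_{-1}$ and $p_0$ in level $0$, and put $p_j$ and $n_j$ in level $j$ for $j \ge 1$. Then $P$ is a local factorization. Its level $0$ is a copy of $\Kos_y$ with both generators even, and each higher level is a copy of $\Kos_x$. The part of $d$ which raises level by one is the saddle followed by $y,z,y,z,\dots$. The map $u$ has degree $2$ and odd weight, and $g$ has degree $3$. Both lower level by at most two. The part of $u$ which lowers level by exactly two is the identity on the copies of $\Kos_x$, except for a saddle from level $2$ to level $0$.

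On any local factorization, let $\omega$ be the diagonal matrix of weights, and let $\delta = \partial_z d$ be the entrywise derivative of $d$. From now on we set $z = x+y$, always after taking derivatives with respect to $z$. Let the derivation $V = x^2\partial_x$ of $\bF[x,y]$ act on coefficients.

\begin{Lem}\label{lem:local}
If $f$ is a matrix over $\bF[x,y,z]$ of weight $|f|$, then
\[
[V + x\omega, f] = |f|\,xf + xy\,\partial_z f.
\]
In particular, $[d, V+x\omega] = xy\,\delta$. Also $[d,\delta] = xy$.
\end{Lem}

\begin{proof}
Modulo two, Euler's identity for the weight reads $x\partial_x f + z\partial_z f + [\omega,f] = |f|f$. By the chain rule, $[V,f] = x^2(\partial_x f + \partial_z f)$. Therefore
\[
[V+x\omega,f] = |f|\,xf + x(x+z)\,\partial_z f,
\]
and $x + z = y$. The last statement is the derivative of $d^2 = xyz$.
\end{proof}

\subsection{The global complex}\label{subsec:global}

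Draw $T^*$ in a disk in $S^2$ and collapse the complementary disk to a point $c_0$. The result is a four-valent plane graph, which we may assume is connected after some Reidemeister II moves. Call its vertices \emph{sites}. Checkerboard color the faces so that placing $\bullet$ at $c_0$ joins the two black corners there.

Let $R$ be the polynomial ring with one variable for each face, with the two variables adjacent to the marked end set to zero. At a site $c$, let $x_c$ be the sum of the variables at the two black corners and $y_c$ the sum at the two white corners. Then
\begin{equation}\label{eq:closed}
\sum_c x_cy_c = \sum_c x_c^2y_c = \sum_c x_cy_c^2 = 0.
\end{equation}
Indeed, each product expands as a sum over the four edges at $c$, and each edge has two ends.

Place $P$ at $c_0$ and a crossing factorization at every other site. Here $\Kos_x$ stands for the resolution which joins the black corners, $\Kos_y$ stands for the other one, and the saddle runs from the $0$-resolution to the $1$-resolution. Substitute $x_c$ and $y_c$ for $x$ and $y$ at the site $c$, and let $Y$ be the tensor product over $R$ of all these factorizations. By \eqref{eq:closed}, $d = \sum_c d_c$ squares to zero. The complex $Y$ is graded by degree and by total level, and it is finite-dimensional in each degree.

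Extend $V$ to the derivation $\sum_{r \text{ black}} r^2\,\partial/\partial r$ of $R$. Since squaring is additive, $V(x_c) = x_c^2$ and $V(y_c) = 0$ at every site. Define
\[
\Gamma = V + \sum_c x_c\omega_c + \sum_{\{c,c'\}} \delta_c\delta_{c'},
\]
where the last sum is over unordered pairs of distinct sites. This map has degree $-2$ and never lowers level.

\begin{Lem}\label{lem:Gamma}
$\Gamma$ is a chain map. Moreover $[\Gamma,u] = 1 + [d,G]$, where $G$ has odd degree and lowers level by at most two.
\end{Lem}

\begin{proof}
Matrices at different sites commute. So Lemma \ref{lem:local} and \eqref{eq:closed} give
\[
[d,\Gamma] = \sum_c x_cy_c\delta_c + \sum_{c \ne c'} x_cy_c\delta_{c'} = \Big(\sum_c x_cy_c\Big)\Big(\sum_c \delta_c\Big) = 0.
\]
Now write $x,y$ for $x_{c_0},y_{c_0}$, and put $u' = \partial_z u$ and $\delta' = \sum_{c \ne c_0}\delta_c$. Differentiating $[d_{c_0},u] = 0$ gives $[\delta_{c_0},u] = [d,u']$. By \eqref{eq:closed}, $[d,\delta'] = xy$. Since $u$ has odd weight, Lemma \ref{lem:local} gives
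\[
[\Gamma,u] = xu + xy\,u' + \delta'[d,u'] = xu + [d,\delta'u'].
\]
By \eqref{eq:g} we may take $G = g + \delta'u'$.
\end{proof}

Let $d_0$ be the level-preserving part of $d$, and put $E = H_*(Y,d_0)$. The first part of the next lemma is the mod $2$ form of Ballinger's computation \cite{Ballinger}. We give a proof because the second part depends on it.

\begin{Lem}\label{lem:E}\leavevmode
\begin{enumerate}
\item With the differential induced by the level-one part of $d$, the complex $E$ is homotopy equivalent to $\Mor(C(T),\bP)/H$. Level corresponds to homological degree, and $u$ induces the periodicity map. Up to an overall shift, degree and level have the same parity on $E$.
\item The level-preserving part of $\Gamma$ induces zero on $E$.
\end{enumerate}
\end{Lem}

\begin{proof}
Choose a level at each site. This determines a resolution $v$ and a summand $Y_v$ of $(Y,d_0)$. Let $a_c \in \{x_c,y_c\}$ correspond to the corners joined at $c$, and let $a'_c$ be the other element. Then $Y_v = R \otimes \Lambda[\theta_c]$, with differential $d_+ + d_-$, where
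\[
d_+ = \sum_c a_c\,\partial/\partial\theta_c, \qquad d_- = \sum_c a'_c(a_c+a'_c)\,\theta_c.
\]
Let $I_v$ be the ideal generated by the $a_c$ and the squares of all linear forms. The complementary regions of $v$ are the vertices of a tree whose edges are the circles of $v$. So $R/(a)$ is a polynomial ring with one generator for each unmarked circle, namely the sum of the variables on its two sides. Thus $R/I_v$ is the reduced Khovanov group of $v$. On it, $x_c+y_c$ is the sum of the dots on the two arcs at $c$.

Let $Z$ be the space of sums $\sum \gamma_c\theta_c$, with $\gamma_c \in \bF$, such that $\sum\gamma_ca_c = 0$. Put $k = \dim Z$. Since the $a_c$ are linear forms, reduction modulo $(a)$ identifies $H_*(Y_v,d_+)$ with $R/(a)\otimes\Lambda Z$. On this module $d_-$ is multiplication by $\sum_c (a'_c)^2\theta_c$.

Regard $R$ as the ring of polynomials on a vector space $U$, and let $U_v$ be the common kernel of the $a_c$. The graph is connected, so $\dim U$ is the number of sites and the forms $x_c,y_c$ span $U^*$. In particular $\dim U_v = k$. The $x_c$ and the $y_c$ involve disjoint sets of variables, so \eqref{eq:closed} gives $\sum_c x_c(\alpha)y_c(\beta) = 0$ for all $\alpha,\beta \in U$. For $\alpha \in U_v$ it follows that $\sum_c a'_c(\alpha)a_c(\beta) = 0$ for all $\beta$. Therefore $\alpha \mapsto \sum_c a'_c(\alpha)\theta_c$ maps $U_v$ into $Z$. This map is injective, and hence is an isomorphism.

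Consequently $\sum_c (a'_c)^2\theta_c = \sum_{i=1}^k X_i^2\zeta_i$, where the $\zeta_i$ are a basis of $Z$ and the $X_i$ are coordinates on $U_v$. The $X_i^2$ form a regular sequence. So the homology of $d_-$ on $R/(a) \otimes \Lambda Z$ is $R/I_v \otimes \Lambda^kZ$, which lies in exterior degree $k$ alone. Hence $H_*(Y_v) \cong R/I_v$. Every class is represented by a cycle with no components in exterior degree below $k$, and the class of such a cycle is its degree $k$ component modulo $I_v$.

This proves (2). The map $V$ has image in $I_vY_v$. So does $x_c\omega_c$, because either $x_c = a_c$, or else the factor at $c$ is $\Kos_y$ and $\omega_c = 0$ on it. Finally, the level-preserving part of $\delta_c$ is multiplication by $a'_c\theta_c$, so the last sum in $\Gamma$ raises exterior degree by two.

For (1), let $v$ and $v'$ differ at one site $c$, and suppose that $v$ has more circles. Then $z_c = x_c+y_c$ is nonzero in $R/I_v$, and $R/I_{v'} = R/(I_v,z_c)$. The two saddles induce homogeneous $R$-linear maps between these cyclic modules, and their composite is $z_c$. The map into $R/I_v$ lands in the annihilator of $z_c$, which is $(z_c)$. So the maps are the quotient map and multiplication by $z_c$. These are Khovanov's merge and split maps. At $c_0$, both $y$ and $z$ act on $\bullet$ as the dot $\epsilon$. The gluing formula now identifies $E$ and the action of $u$.

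Each $H_*(Y_v)$ lies in degrees of one parity. The saddles are nonzero and have odd degree, and consecutive copies of $\Kos_x$ in $P$ differ by an odd shift. This proves the statement about parity.
\end{proof}

\subsection{The length of a special curve}\label{subsec:length}

\begin{proof}[Proof of Proposition \ref{prop:F}]
Choose a deformation retraction of $(Y,d_0)$ onto $E$ which is homogeneous for degree and level. Since $Y$ is finite-dimensional in each degree, the homological perturbation lemma \cite{Crainic} turns it into a deformation retraction of $(Y,d)$ onto a complex $(E,\tilde d)$. None of the maps involved lowers level. Transfer $\Gamma$ and $u$ to chain maps $\tilde\Gamma$ and $\tilde u$ of $(E,\tilde d)$. By Lemma \ref{lem:Gamma},
\begin{equation}\label{eq:transfer}
[\tilde\Gamma,\tilde u] = 1 + [\tilde d,\tilde G],
\end{equation}
where $\tilde G$ has odd degree and lowers level by at most two.

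Use subscripts for the change in level. By Lemma \ref{lem:E}, a map of $E$ of even degree has only even components, a map of odd degree has only odd components, and $\tilde\Gamma_0 = 0$. So
\[
\tilde d = \tilde d_1 + \tilde d_3 + \cdots, \quad
\tilde\Gamma = \tilde\Gamma_2 + \tilde\Gamma_4 + \cdots, \quad
\tilde u = \tilde u_{-2} + \tilde u_0 + \cdots, \quad
\tilde G = \tilde G_{-1} + \tilde G_1 + \cdots.
\]
Here $\tilde d_1$ and $\tilde u_{-2}$ are the differential and the periodicity map of Lemma \ref{lem:E}. The lowest component of $[\tilde d,\tilde\Gamma] = 0$ says that $\tilde\Gamma_2$ commutes with $\tilde d_1$. The lowest component of \eqref{eq:transfer} is
\[
[\tilde\Gamma_2,\tilde u_{-2}] = 1 + [\tilde d_1,\tilde G_{-1}].
\]
Let $F$ be the map induced by $\tilde\Gamma_2$ on $H_*(E,\tilde d_1) \cong \hom(C(T),\bP)$.
\end{proof}

Now we can prove the two structure conjectures.

\begin{proof}[Proof of Theorem \ref{thm:main}]
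Suppose that $\rKh(T)$ has a special component of length $m$. By Proposition \ref{prop:pieces} we may twist $T$ so that $\bar M_m$ is a summand of $\bar C(T)$. Then $\hom(M_m,\bP)$ is a direct summand of the $\bF[u]$-module $\hom(C(T),\bP)$. So is its part $W$ of even homological degree.

Since $\hom(M_m,\bullet) = 0$, we have $\hom(M_m,\bP) \cong \hom(M_m,\circ)$. So $\dim W = m/2$ by Lemma \ref{lem:special}. The inclusion of $W$ and the projection to $W$ commute with $u$. Composing them with $F$ gives an endomorphism $F_W$ of $W$ with $[F_W,u] = 1$. A commutator has trace zero, so $m/2$ is even.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:watson}]
By \cite[Section 3]{KWZstrong}, $\varkappa(J,\rho)$ is the sum of the pairings of the special components with an arc whose slope is at distance one from theirs. By Lemma \ref{lem:special}, a component of length $m$ contributes generators in degrees $0,2,3,\dots,m-1,m+1$, up to shift and sign. When $4 \mid m$, this set is the disjoint union of the sets $\{0,2,3,5\} + 4i$ for $0 \le i < m/4$. The statement about the slope is deduced from this in \cite[Section 3]{KWZstrong}, using the fact that $T(0)$ has determinant zero.
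\end{proof}

\section{Conway spheres and torsion}\label{sec:torsion}

For a class in $\hom(C,C')$ represented by $f \in \Mor(C,C')$, put $\phi(f) = H^{-1}[d,f]$. This defines a map $\phi$ of bidegree $(1,2)$ on $\hom(C,C')$, and it satisfies the Leibniz rule for composition. Under the gluing formula, $\phi$ is Turner's differential \cite{Turner} on $\rKh$.

\begin{Lem}\label{lem:turner}
If $\phi \ne 0$ on $\rKh(K)$, then $\Kh(K;\bz)$ has a $\bz/2\bz$ summand.
\end{Lem}

\begin{proof}
The reduced complex is the image of $X_p$, and $X_p\nu$ is a retraction onto it. So $\rKh(K)$ injects into $\Kh(K)$, and Turner's differential is nonzero on $\Kh(K)$. That differential equals $\beta\nu + \nu\beta$, where $\beta$ is the Bockstein \cite{Shu21}. Hence $\beta \ne 0$.
\end{proof}

\begin{Def}
A pair $(C,C')$ is \emph{inert} if $\phi = 0$ on $\hom(C,C')$.
\end{Def}

By duality, neither this condition nor $\dim\hom(C,C')$ depends on the order of the pair. Let $t$ be the endomorphism of $\bar N_n$ which maps each $\bullet_j$ to $\bullet_{j+1}$ by the identity. Because $D + S^2 = H$, we have $\phi(t) = t^2$. For the same reason, the identity matrix between the two versions of $N_n$ is sent to $t$ by $\phi$.

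\begin{Lem}\label{lem:restrict}
Suppose that $(C(T_1),C(T_2))$ is inert. With a suitable choice of version for each rational piece, $(A,B)$ is inert for every piece $A$ of $T_1$ and every piece $B$ of $T_2$.
\end{Lem}

\begin{proof}
Let $\iota_A$ and $\pi_A$ be the inclusion and projection of $\bar A$. Then $\lambda = \pi_A\phi(\iota_A) = \phi(\pi_A)\iota_A$ is an endomorphism of $\bar A$ of bidegree $(1,2)$. Twist so that $A$ is $N_n$ or $M_m$. For degree reasons, the components of $\lambda$ are scalars $\bullet_j \to \bullet_{j+1}$. These scalars are all equal because $\lambda$ is a chain map. For $M_m$ the first arrow $S$ forces them to vanish. For $N_n$ we have $\lambda = 0$ or $\lambda = t$, and changing the version adds $t$ to $\lambda$. So we may arrange that $\lambda = 0$ for every piece. Then for $f \in \hom(A,B)$, the Leibniz rule gives
\[
\phi(f) = \pi_B\,\phi(\iota_B f\pi_A)\,\iota_A = 0. \qedhere
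\]
\end{proof}

Let $\chi(C,C')$ be the graded Euler characteristic of $\hom(C,C')$ at $q = \sqrt{-1}$. In $N_n$ or $M_m$ all the generators $\bullet$ contribute equally to $\chi$, and the two generators $\circ$ cancel. Also $|\chi(Q_s,Q_{s'})|$ is the determinant $\Delta(s,s')$ of a two-bridge link. So pieces $A,B$ of slopes $s,s'$ and lengths $\ell,\ell'$ satisfy
\begin{equation}\label{eq:chi}
\dim\hom(A,B) \ge |\chi(A,B)| = \ell\ell'\Delta(s,s').
\end{equation}
From here on, special pieces have length at least four, as Theorem \ref{thm:main} guarantees. The next lemma would be false for $M_2$.

\begin{Lem}\label{lem:pairs}
Suppose that $s \ne s'$ and $B$ is rational. If $(A,B)$ is inert, then $A$ is rational, $\ell \le 2$, and $\Delta(s,s') \le 2$.
\end{Lem}

\begin{proof}
Twist so that $A$ is $N_\ell$ or $M_\ell$. First let $B = Q_{1/k}$, so that $\Delta = 1$.

If $A = M_\ell$, then the exact triangles for $Q_{1/k}, Q_{1/(k+1)}, Q_0$ and Lemma \ref{lem:special}(2) identify $\hom(A,B)$ with $\hom(M_\ell,\circ)$, compatibly with $\phi$. This space has dimension $\ell$, and $\phi \ne 0$ on it by Lemma \ref{lem:special}(3), since $\ell \ge 4$.

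If $A = N_\ell$, then $\Mor(A,B)/H$ is a complex of free $\bF[t]/(t^\ell)$-modules. Its reduction modulo $t$ computes $\hom(\bullet,B) \cong \bF$. So $\hom(A,B) \cong \bF[t]/(t^\ell)$. If the pair is inert, then $ft^2 = \phi(ft) + \phi(f)t = 0$ for all $f$, and hence $\ell \le 2$.

Next let $B = Q_{s'}$ with $\Delta(0,s') \ge 2$. Then $B$ lies in an exact triangle with its Farey parents $Q_{s_1}$ and $Q_{s_2}$. The numbers $\Delta(0,s_1)$ and $\Delta(0,s_2)$ are positive and coprime, and their sum is $\Delta(0,s')$. By induction, equality holds in \eqref{eq:chi}, and the long exact sequence for $\hom(A,-)$ breaks into short exact sequences. These commute with $\phi$. So if $(A,Q_{s'})$ is inert, then so is each $(A,Q_{s_i})$.

A general rational piece $B$ is an iterated cone of $\ell'$ copies of $Q_{s'}$. Again \eqref{eq:chi} forces the exact sequences to be short, so inertness passes from $(A,B)$ to $(A,Q_{s'})$. Descending to distance one shows that $A = N_\ell$ with $\ell \le 2$.

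The same argument in the first variable shows that $(\bullet,Q_{s'})$ is inert. A slope at distance at least four from $0$ has a Farey parent at distance at least three. So if $\Delta(0,s') \ge 3$, we can descend to an inert pair at distance exactly three. That pair computes the homology of a trefoil, on which $\phi \ne 0$.
\end{proof}

The \emph{connectivity} of a tangle is the way its strands pair up the four ends. The connectivity of a slope $s$ is that of $Q_s$. Two slopes have different connectivities exactly when the distance between them is odd.

\begin{Lem}\label{lem:specials}
Two special pieces whose slopes have different connectivities do not form an inert pair.
\end{Lem}

\begin{proof}
By Lemma \ref{lem:special}(1), two of $D_\bullet, D_\circ, S^2$ are null-homotopic on a special piece of slope $s$. They are the two which belong to the ends not joined to $*$ in $Q_s$. So all three act null-homotopically on $\Mor(A,B)$, and so does their sum $H$. Therefore $\Mor(A,B)$ is homotopy equivalent to a sum of complexes $\bF[H] \xrightarrow{H} \bF[H]$. The sum is not empty, by \eqref{eq:chi}.
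\end{proof}

For odd length, the next lemma is due to Kotelskiy, Watson, and Zibrowius; see \cite{KWZmutation}.

\begin{Lem}\label{lem:connectivity}
If $T$ has a rational piece of slope $s$ whose length $n$ is odd or equal to two, then $s$ has the same connectivity as $T$.
\end{Lem}

\begin{proof}
Twist so that $s = 0$, and work modulo $H$. Follow the strand which starts at $*$. Let $\xi_1,\dots,\xi_k$ be the backwards saddles at the crossings it passes, in order, and let $X_0 = 0, X_1,\dots,X_k$ be dots on its successive edges. Then $[d,\xi_j] = X_{j-1}+X_j$. Also $(X_{j-1}+X_j)\xi_j = 0$, because both dots lie on the saddle. So $\xi = \sum_j \xi_j$ and $e = \sum_{i<j}\xi_i\xi_j$ satisfy
\[
[d,\xi] = X_k, \qquad [d,e] = \sum_j (X_0+X_{j-1})\xi_j + \sum_j (X_j+X_k)\xi_j = X_k\xi.
\]
If $T$ does not have the connectivity of $\bullet$, then $X_k$ acts on $\bullet$ as $\epsilon$. Composing with the inclusion and projection of $\bar N_n$ gives endomorphisms $\xi'$ and $e'$ with $[d,\xi'] = \epsilon$ and $[d,e'] = \epsilon\xi'$.

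These are matrices over $\bF[\epsilon]/(\epsilon^2)$. The trace of the first equation is $0 = n\epsilon$, so $n$ is even. If $n = 2$, then $e' = 0$ because it has homological degree $-2$. So $\xi'$ is divisible by $\epsilon$. Then $[d,\xi'] = 0$, a contradiction.
\end{proof}

The last ingredient is due to Kotelskiy, Lidman, Moore, Watson, and Zibrowius \cite[Section 3]{KLMWZ}: \emph{if $\rKh(T)$ consists of rational components of a single slope, then $T$ is split.} So a tangle whose pieces are all rational and of one slope is split.

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Write $K = T_1^* \cup T_2$, where neither $T_i$ is split. By Lemma \ref{lem:turner} it suffices to show that $(C(T_1),C(T_2))$ is not inert. Suppose that it is, and choose pieces as in Lemma \ref{lem:restrict}.

The dimension of $\rKh(K)$ is odd, and a piece of even length pairs with anything in even dimension. So $T_1$ and $T_2$ have rational pieces of odd length, say of slopes $a$ and $b$. By Lemma \ref{lem:connectivity} these slopes have the connectivities of $T_1$ and $T_2$, which differ because $K$ is a knot.

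Suppose that one of the tangles, say $T_1$, has a piece $A$ of length at least three. By Lemma \ref{lem:pairs}, every rational piece of $T_2$ has the same slope as $A$, and so that slope is $b$. Since $T_2$ is not split, it has a special piece $B$. By Lemma \ref{lem:pairs} again, every rational piece of $T_1$ has the same slope as $B$, and so that slope is $a$. As $a \ne b$, the piece $A$ is special. This contradicts Lemma \ref{lem:specials}.

So every piece is rational of length one or two, and has the connectivity of its tangle. Neither tangle is split, so $T_1$ has a piece of slope $a' \ne a$ and $T_2$ has a piece of slope $b' \ne b$. The four distances from $a,a'$ to $b,b'$ are odd, and by Lemma \ref{lem:pairs} they all equal one. Twist so that $a = \infty$. Then $b$ and $b'$ are distinct integers of the same parity, and $a' = p/q$ with $q$ even and positive. From $|p-qb| = |p-qb'| = 1$ we get $q|b-b'| \le 2$. But $q|b-b'| \ge 4$.
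\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:replacement}]
Write $K = T^* \cup Q_b$ and $L = T^* \cup Q_s$ with $s \ne b$. By Lemmas \ref{lem:turner} and \ref{lem:restrict}, $(A,Q_b)$ is inert for each piece $A$ of $T$. It is enough to show that $\dim\hom(A,Q_b) \le \dim\hom(A,Q_s)$. Let $A$ have slope $a$ and length $\ell$. Note that $\dim\hom(A,Q_a)$ is $2$ if $A$ is rational and $0$ if $A$ is special.

If $a = b$, then $\ell \ge 3$ by Lemma \ref{lem:connectivity}, since $T$ and $b$ have different connectivities. So $\dim\hom(A,Q_b) \le 2 < \ell \le \dim\hom(A,Q_s)$ by \eqref{eq:chi}.

If $a \ne b$, then $A$ is rational, $\ell \le 2$, and $\Delta(a,b) \le 2$ by Lemma \ref{lem:pairs}. The distance is odd by Lemma \ref{lem:connectivity}, so it is one, and $\dim\hom(A,Q_b) = \ell$. On the other hand $\dim\hom(A,Q_s)$ is at least $\ell$ if $s \ne a$, and it is $2$ if $s = a$.
\end{proof}

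\begin{proof}[Proof of Corollary \ref{cor:torsion}]
A prime arborescent knot either has an essential Conway sphere or is a Montesinos knot, where we include two-bridge knots \cite{BS}. Theorem \ref{thm:sphere} covers the first case. Montesinos knots are semi-adequate \cite{LT}, so Cheng's theorem \cite{Cheng} covers the second.

Suppose that $K$ has no 2-torsion and is one rational replacement from the unknot or the two-component unlink. Then $\dim\rKh(K) \le 2$ by Theorem \ref{thm:replacement}. This dimension is odd, so it is one, and $K$ is the unknot by Kronheimer and Mrowka's theorem \cite{KM}. Finally, cutting the M\"obius band bounded by a $(2,n)$-cable knot is a rational replacement which produces the unknot.
\end{proof}

A prime counterexample to Shumakovitch's conjecture would therefore have no essential Conway sphere. For such a knot, every Conway sphere bounds a split tangle, and our method gives only the inequality of Theorem \ref{thm:replacement}.

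\end{document}
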